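\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\Lh}{\mathcal L_{\rm ham}}
\newcommand{\Lf}{\mathcal L_{\rm FD}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}

\begin{document}
\title[Convergence rate for the hyperbolic $\Phi^4_3$ model]{On the $L^2$-convergence rate of the hyperbolic $\Phi^4_3$ model throughout the high-temperature phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lattice hyperbolic $\Phi^4_3$ model, which is the underdamped Langevin dynamics of the $\Phi^4_3$ measure, converges to equilibrium in $L^2$ at an exponential rate independent of both the lattice spacing and the volume. The coupling and the friction are arbitrary. The only hypothesis is bounded susceptibility, which is also necessary. As a consequence, the stationary dynamics has continuum limit points on $\mathbb R^3$, all of them exponentially mixing. The proof establishes a space-time Poincar\'e inequality without any lower bound on the Hessian of the potential.
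\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the renormalized cubic wave equation in three dimensions with damping and space-time white noise. On the torus $\Lambda=\eps\mathbb Z^3/L\mathbb Z^3$, with $\eps\in\{2^{-1},2^{-2},\dots\}$ and $L\in\{1,2,\dots\}$, it reads
\begin{equation}\label{sde}
\mathrm d\phi_t=v_t\dd t,\qquad
\mathrm dv_t=\bigl(\Delta\phi_t-\phi_t-W(\phi_t)-\gamma v_t\bigr)\dd t+\sqrt{2\gamma}\dd\mathsf B_t .
\end{equation}
Here $\Delta$ is the lattice Laplacian, $\mathsf B$ is a standard Brownian motion in $\cH=L^2(\Lambda)$, and
\[
W(\phi)=\lambda\phi^3+\Bigl(m-3\lambda C_1(0)+6\lambda^2\int C_1(x)^3\dd x\Bigr)\phi,\qquad C_s=(s-\Delta)^{-1},
\]
with $\lambda>0$ and $m\in\mathbb R$. Define $U$ by $\nabla U=(1-\Delta)\phi+W(\phi)$. Then \eqref{sde} is the underdamped Langevin dynamics for $U$. Its invariant law $\rho$ is the product of the lattice $\Phi^4_3$ measure $\mu\propto e^{-U}$ and the standard Gaussian measure on $\cH$. Its generator is
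\[
\cL=\Lh+\gamma\Lf,\qquad \Lh=(v,\nabla_\phi)-(\nabla U,\nabla_v),\qquad \Lf=-\nabla_v^*\nabla_v .
\]

The overdamped dynamics has a spectral gap uniform in $\eps$ and $L$ exactly when the susceptibility is bounded \cite{BD}. Cao, Lu and Wang \cite{CLW} turn such a gap into a dimension-free rate for the underdamped dynamics when $\nabla^2U$ is bounded below. That lower bound is lost as $\eps\to0$. Barashkov, Di Ges\`u and Laarne \cite{BDL} obtained volume-uniform rates in two dimensions and left volume uniformity in three dimensions open. We settle that question. Section~\ref{sec:main} states the results and Section~\ref{sec:lit} compares them with earlier work.

\subsection*{Notations}
Integrals over $\Lambda$ mean $\eps^3\sum$. Kernels, gradients and Dirac masses $\delta_x$ are normalized accordingly. We write $(\cdot,\cdot)$ and $|\cdot|$ for the product and norm of $\cH$, and $|\cdot|_r$ for the norm of $L^r(\Lambda)$. For points, $|x-y|$ is the maximum distance on the torus, $\Lambda(x,r)$ is the corresponding closed ball, and $\varrho_x(y)=(1+|x-y|)^{-1}$. The norm $\|\cdot\|_p$ is the $L^p$ norm in probability, with tensors measured in Hilbert--Schmidt norm, and $\|\cdot\|=\|\cdot\|_2$. The projection $\Pi$ integrates out $v$, and $H_v^{-1}$ is the dual of the Gaussian Sobolev space in $v$. We put
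\[
\omega=(1-\Delta)^{1/2},\qquad K_s=(s-1)C_s,\qquad c_s=C_1(0)-C_s(0)\les\sqrt s,\qquad k_s=-\partial_sC_s=C_s*C_s,
\]
and use the standard bound $0\le C_s(x)\le C_1(x)\les e^{-c|x|}/(|x|+\eps)$ for $s\ge1$. Constants do not depend on $\eps$ or $L$ unless we say so.

\subsection{Assumptions and main results}\label{sec:main}

\begin{assumption}\label{ass}
The susceptibility $\chi=\int\mu(\phi(0)\phi(x))\dd x$ is at most $\bar\chi$.
\end{assumption}

\begin{remark}
Validity of Assumption~\ref{ass} uniformly in $\eps$ and $L$ defines the high-temperature phase $m>m_c(\lambda)$. For fixed $L$ it holds uniformly in $\eps$ for all $\lambda$ and $m$. See \cite[Section 1]{BD}.
\end{remark}

\begin{theorem}\label{thm1}
There are $\eps_0,c>0$, depending only on $\lambda,m,\bar\chi$, with the following property. Under Assumption~\ref{ass}, for all $\eps\le\eps_0$, all $L$, all $\gamma>0$ and all $f\in L^2(\rho)$ with $\rho(f)=0$,
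\[
\|e^{t\cL}f\|\le e^{\pi/2}e^{-\nu t}\|f\|,\qquad \nu=\frac{c\gamma}{(1+\gamma)^2}.
\]
The same holds for randomized Hamiltonian Monte Carlo, whose generator is $\Lh-\gamma(1-\Pi)$. Conversely, if $\|e^{t\cL}f\|\le Me^{-\nu' t}\|f\|$ for all such $f$ and some $\nu'>0$, then $\chi\le(M/\nu')^2$.
\end{theorem}

\begin{corollary}\label{cor}
Fix $\gamma>0$, and let $\eps\to0$ and $L\to\infty$ along any sequence satisfying Assumption~\ref{ass}. The stationary solutions of \eqref{sde}, viewed as periodic distributions, are tight in $C([0,\infty);\mathcal S'(\mathbb R^3)^2)$. Every limit point is stationary and satisfies
\[
|\Cov(F,G)|\le e^{\pi/2}e^{-\nu t}\sqrt{\Var F\,\Var G}
\]
whenever $F$ depends on the path before time $t_0$ and $G$ on the path after time $t_0+t$.
\end{corollary}

\begin{remark}
(i) The rate has order $\gamma$ for small $\gamma$ and $1/\gamma$ for large $\gamma$, as for the free field. (ii) For $\eps>\eps_0$ the potential is uniformly semiconvex, and \cite{BD,CLW} apply directly. (iii) We do not prove uniqueness of the limit points or pathwise well-posedness of the continuum equation. We also do not track the dependence of $c$ on $\bar\chi$.
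\end{remark}

Theorem~\ref{thm1} comes from the following space-time Poincar\'e inequalities.

\begin{theorem}\label{thm2}
Under the same hypotheses, every $f\in C_c^\infty(\mathbb R\times\cH^2)$ satisfies
\begin{align*}
\|f-\rho(f)\|_{L^2(\mathrm dt\otimes\rho)}&\les\|\nabla_vf\|_{L^2(\mathrm dt\otimes\rho)}+\|(\partial_t-\Lh)f\|_{L^2(\mathrm dt\otimes\mu;H_v^{-1})},\\
\|f-\rho(f)\|_{L^2(\mathrm dt\otimes\rho)}&\les\|(1-\Pi)f\|_{L^2(\mathrm dt\otimes\rho)}+\|(\partial_t-\Lh)f\|_{L^2(\mathrm dt\otimes\rho)},
\end{align*}
where $\rho(f)$ is a function of $t$ and the constants depend only on $\lambda,m,\bar\chi$.
\end{theorem}

We follow the idea of \cite{CLW}, which builds on \cite{AAMN}: write $\Pi f$ as the divergence of a vector field $F$ with one square-integrable derivative, and test the equation against $(v,F)$. In \cite{CLW} the derivative of $F$ is controlled by Bochner's formula, which is where the Hessian enters. We instead construct $F$ scale by scale along stochastic localization, and accept an error in the divergence equation. At each scale the error is a conditional covariance of $\Pi f$ with the force $W$. Nearby scales of $W$ contribute little, by an expansion of the covariance that holds in every external field. The remaining scales are not small in $L^2$, but they oscillate in time and have small time averages. Finite speed of propagation and spatial mixing let us sum these local gains without losing a factor of the volume.

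\subsection{Literature review and comparison}\label{sec:lit}

(i) \emph{Singular wave dynamics.} Tolomeo \cite{Tol} proved ergodicity of the hyperbolic $P(\Phi)_2$ model. Bringmann, Deng, Nahmod and Yue \cite{BDNY} constructed the undamped $\Phi^4_3$ wave dynamics on the torus and proved invariance of the Gibbs measure.

(ii) \emph{Convergence in $L^2$.} The method of \cite{CLW} was extended to randomized Hamiltonian Monte Carlo in \cite{LW}. The closest work to ours is \cite{BDL}, which replaces semiconvexity by a log-Sobolev inequality and exponential moments for the bottom of the spectrum of $\nabla^2U$. One version of that preprint also states an $\eps$-uniform rate for $\Phi^4_3$ at $L=1$. It explains that its spatial localization destroys the renormalization in three dimensions, and asks for volume-uniform estimates. We use none of its results.

(iii) \emph{Convergence in entropy.} Li and Lu \cite{LL} build a hypocoercive corrector scale by scale along the Polchinski flow, an idea that our test field shares. They treat bounded perturbations of Gaussian fields whose smoothed Hessian, maximized over the field, has small $L^2$ norm in the scale. This covers the weakly coupled sine-Gordon model, but not $\Phi^4_3$.

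\begin{center}
\begin{tabular}{c|c|c|c}
 & model & uniform in & criterion\\\hline
\cite{CLW} & semiconvex potentials & dimension & $L^2$\\
\cite{BDL} & $\Phi^4_2$, sine-Gordon & $\eps$, $L$ & $L^2$\\
\cite{BDL}, as stated & $\Phi^4_3$, $L=1$ & $\eps$ & $L^2$\\
\cite{LL} & sine-Gordon, weak coupling & $\eps$, $L$ & entropy\\
This work & $\Phi^4_3$, all $m>m_c(\lambda)$ & $\eps$, $L$ & $L^2$
\end{tabular}
\end{center}

Several tools are borrowed. Stochastic localization and conservation of variance come from \cite{El,CE}, and their combination with the Ding--Song--Sun inequality \cite{DSS} comes, in Polchinski form, from \cite{BD}. The Lipschitz argument in Lemma~\ref{loc} is that of \cite{MS}. Lemma~\ref{tail} is a relative of the tail bound in \cite{HS}, and Lemma~\ref{weight}(b) is a higher-order log-Sobolev inequality in the spirit of \cite{Fe}. Lemma~\ref{osc} is a stationary normal-form version of the multilinear smoothing used in \cite{BDNY}.

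\section{Proofs}

Lemmas~\ref{decay}--\ref{weight} concern only the measure $\mu$. Lemmas~\ref{osc}--\ref{far} treat the small scales of the force, and Lemma~\ref{test} constructs the test field. The theorems are proved last. Throughout, $q\ge1000$ is a large absolute constant and $\kappa=3/q$. All other exponents are chosen before $\kappa$ and do not depend on it. The threshold $s_*$ is enlarged, and $\eps_0$ reduced, finitely many times.

For $s\ge1$ and $h\in\cH$ let $\mu_{s,h}\propto e^{-(s-1)|\phi|^2/2+(h,\phi)}\mu$. Denote its mean by $a_s(h)$ and its covariance by $\Sigma_s(h)=\nabla a_s(h)$, and put
\[
w_s=\mu_{s,h}(W)=h-C_s^{-1}a_s,\qquad D_s=\Sigma_s-C_s,\qquad S_s=\Sigma_s(0),\qquad \chi_s=\int S_s .
\]
We use four known facts.
\begin{itemize}
\item[(F1)] For every $h$, $0\le\Sigma_s(h)(x,y)\le S_s(x-y)$; see \cite{DSS} and \cite[Section 2]{BD}. That result holds for every ferromagnetic $\phi^4$ measure. By Griffiths' inequality, the bound therefore persists if $\mu_{s,h}$ is conditioned on the values of $\phi$ in a subset of $\Lambda$.
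\item[(F2)] For large $s$, $\chi_s-1/s$ is bounded by an integrable function independent of $\eps$ and $L$ \cite[Proposition 4.1]{BD}. Since $\chi_s\le\bar\chi$ is decreasing, $\chi_s\les1/s$ and $\int_s^\sigma\chi_\tau\dd\tau\le\log(\sigma/s)+C$ for all $1\le s\le\sigma$.
\item[(F3)] If $\int\psi=0$, then $\log\mu_{s,0}(e^{(\psi,\phi)})\le\frac12(\psi,(-\Delta)^{-1}\psi)$ \cite{FSS}.
\item[(F4)] The fourth cumulants of $\mu_{s,0}$ are nonpositive (Lebowitz' inequality; see \cite[Chapter 4]{GJ}). Hence $-\partial_sS_s\le S_s*S_s$.
\end{itemize}

\begin{lemma}\label{decay}
There is $c_0>0$ such that, whenever $\theta\ge0$ and $\eps^{-2}(\cosh\eps\theta-1)\le c_0s$,
\[
|e^{\theta|x|}S_s|_1\les s^{-1},\qquad |S_s|_{5/2}\les s^{-1/10},\qquad |e^{\theta|x|/14}S_s|_r\les s^{\frac12-\frac3{2r}}\quad(1\le r\le\tfrac94).
\]
The same bounds hold for $C_s$. Moreover $\|(\psi,\phi)\|_{L^p(\mu)}\les\sqrt p\,|\omega^{-1}\psi|$.
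\end{lemma}
\begin{proof}
Let $u(s)=\int(\cosh\theta x_1-1)S_s$, with $|x_1|\le L/2$. By (F4) and evenness in $x_1$, $-u'\le u(2\chi_s+u)$. For fixed $\eps$ and $L$, Laplace's method gives $s^2u(s)\to2\eps^{-2}(\cosh\eps\theta-1)$. Thus $u(\sigma)\les c_0s\sigma^{-2}\exp\int_\sigma^\infty u$ for $\sigma\ge s$. For small $c_0$, continuity gives $\int_s^\infty u\le1$, and the first bound follows. By (F2) and (F3), $\hat S_s\les\hat C_s$. Hausdorff--Young gives the second bound and H\"older the third. The same proof applies to $C_s$. For the last claim, use (F3) on the modes with $-\Delta\ge1$. On the other modes use that $\Sigma_1(h)\le\bar\chi$ for all $h$.
\end{proof}

We may take $\theta=c\min(\sqrt s,1/\eps)$. For any fixed $K$ we may also take $\theta=K\log s$, if $\eps\le\eps_0$ and $s\ge s_*$. Hence polynomial weights pass through $C_s$ and $\Sigma_s$ at the cost of a constant. Also, for fixed $\eta>0$, the parts of their kernels with $|x-y|\ge\eta/2$ gain a factor $s^{-10}e^{-|x-y|}$. We call these two facts \emph{locality}.

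Let $\phi\sim\mu$, let $(Z_s)_{s\ge1}$ be an independent Brownian motion in $\cH$ with $Z_1=0$, and put $h_s=(s-1)\phi+Z_s$. The velocity $v$ is independent of both. We write $\E_s$, $\Cov_s$, $\|\cdot\|_{p|s}$ for conditioning on $(h_\tau)_{\tau\le s}$, and evaluate $a_s,\Sigma_s,w_s$ at $h_s$. The conditional law of $\phi$ is $\mu_{s,h_s}$. There is a Brownian motion $B$ such that \cite{El,CE}
\begin{equation}\label{mart}
\mathrm dh_s=a_s\dd s+\mathrm dB_s,\qquad \mathrm d\,\E_sG(\phi)=(\Cov_s(G,\phi),\mathrm dB_s).
\end{equation}
In particular $\mathrm da_s=\Sigma_s\dd B_s$ and, by integration by parts, $\mathrm dw_s=-C_s^{-1}D_s\dd B_s$. We measure the local size of the field by
\[
\beta_s(x)=s^{-1+\kappa}\bigl(|\varrho_xa_s|_q+s^{1/4}\bigr)^2,\qquad\text{so that}\qquad \beta_s(y)\le(1+|x-y|)^2\beta_s(x).
\]

\begin{lemma}\label{loc}
Let $1\le s\le\sigma$ and $p\ge2$.
\begin{itemize}
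\item[(a)] $\Ent_s(u^2)\les\sigma^2s^{-1}\E_s|\nabla u|^2$ for $u=u(h_\sigma)$. Also $\|G-\E_sG\|_{p|s}\les\sqrt{p/s}\,\|\nabla G\|_{p|s}$ for Hilbert-valued $G(\phi)$. The latter persists after conditioning $\phi$ on a subset of $\Lambda$.
\item[(b)] For real $G(\phi)$, $\Var G\les s\,\E\Var_sG$, and $\|\nabla_h^k\E_sG\|_{HS}^2\les_ks^{-k}\Var_sG$ for $k\ge1$.
\item[(c)] $\|a_\sigma(x)-a_s(x)\|_{p|s}\les\sqrt p\,\sigma^{1/4}$ and $\|\beta_\sigma(x)\|_{p|s}\les p\,(s/\sigma)^{1/2-\kappa}\beta_s(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Perturb $\mathrm dB$ by $b\dd\tau$ on $[s,\infty)$. The variation of $h$ solves $\partial_\tau\delta h=\Sigma_\tau\delta h+b$, so (F2) gives
\begin{equation}\label{lip}
|\delta h_\sigma|\les\sigma s^{-1/2}\|b\|_{L^2(\mathrm d\tau)} .
\end{equation}
Since $\phi=\lim h_\sigma/\sigma$, part (a) follows from the Gaussian log-Sobolev and $L^p$ Poincar\'e inequalities. Only (F1) and (F2) were used, so conditioned measures are covered.

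By \eqref{mart}, $\partial_s\E\Var_sG\ge-\chi_s\E\Var_sG$, which gives the first claim in (b). Next, $\nabla_h^k\E_sG=\Cov_s(G,P_k)$, where $P_k$ is the $k$th derivative at $\psi=0$ of $e^{(\psi,\phi)}/\E_se^{(\psi,\phi)}$. For a symmetric tensor $\Xi$, the variable $\langle\Xi,P_k\rangle$ is centered and has gradient $k\,\Xi P_{k-1}$. By (a) and induction its variance is $\les_ks^{-k}\|\Xi\|_{HS}^2$.

Finally, the quadratic variation of $a(x)$ up to time $\sigma$ is at most $\int_1^\sigma|S_\tau|^2\dd\tau\les\sqrt\sigma$. Together with $\beta_s\ge s^{-1/2+\kappa}$, this gives (c).
\end{proof}

The next lemma expands the covariance in an arbitrary external field. Put
\[
\wick{a_s^2}=a_s^2-c_s,\qquad A_s=-3\lambda C_s\wick{a_s^2}C_s,\qquad R_s=D_s-A_s .
\]

\begin{lemma}\label{exp}
For all $h,u\in\cH$, $x\in\Lambda$ and $s\ge1$,
\[
|D_su|\les s^{-1}|\beta_su|,\qquad |(u,D_su)|\les s^{-1}|\beta_s^{1/2}u|^2,\qquad |D_s\delta_x|\les s^{-1/4}\beta_s(x).
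\]
For $s\ge s_*$ we also have $|R_su|\les s^{-1}|\beta_s^2u|$ and $|R_s\delta_x|\les s^{-1/4}\beta_s(x)^2$.
\end{lemma}
\begin{proof}
Let $|\psi|_{(s)}=\inf\{|\psi_1|+s^{3/4}|\psi_2|_1:\psi=\psi_1+\psi_2\}$. For an operator $M$, let $n_{s,x}(M)$ be the supremum of $s|M\psi|$ over $\psi$ supported in $\Lambda(x,1)$ with $|\psi|_{(s)}\le1$. For $\psi$ supported in $\Lambda(x,2)$ and fixed $j$, Lemma~\ref{decay} with H\"older's and Young's inequalities gives
\begin{equation}\label{young}
|C_s\psi|+|\Sigma_s\psi|\les s^{-1}|\psi|_{(s)},\qquad |b\,C_s\psi|\les s^{-1+\kappa}|\varrho_x^jb|_{q/2}|\psi|_{(s)} .
\end{equation}
So $n_{s,x}(D_s)\les1$ and $n_{s,x}(A_s)\les\beta_s(x)$. Put $r_s(x)=n_{s,x}(R_s)\les1+\beta_s(x)$. We will find $\beta_0\in(0,1)$ such that, for $s\ge s_*$,
\begin{equation}\label{boot}
\mathsf K(s):=\max\{r_s(x)/\beta_s(x)^2:\ x\in\Lambda,\ h\in\cH,\ \beta_s(x)\le\beta_0\}\le1/\beta_0 .
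\end{equation}
This gives $r_s\les\beta_s^2$ and $n_{s,x}(D_s)\les\beta_s(x)$ for all $h$. The lemma follows by cutting $u$ into unit cubes and using locality. For $s\le s_*$ the bounds on $D_s$ are trivial.

\emph{Step 1: large $s$.} The map $h\mapsto a_s(h)$ is a diffeomorphism of $\cH$ depending smoothly on $s$, so $\mathsf K$ is continuous. In this step only, constants depend on $\eps$ and $L$. If $\beta_s(x)\le1$, then $|a_s|_\infty\les\sqrt s$. The potential of $\mu_{s,h}$ has Hessian $\mathsf H=s+3\lambda\phi^2+O(1)$, and $\E_s|\phi^2-a_s^2|\les1$. The Cram\'er--Rao and Brascamp--Lieb inequalities $(\E_s\mathsf H)^{-1}\le\Sigma_s\le\E_s\mathsf H^{-1}$ give $\Sigma_s=(s+3\lambda a_s^2)^{-1}+O(s^{-2})$. Hence $r_s\les s^{-2\kappa}\beta_s^2$, and $\mathsf K(s)\to0$ as $s\to\infty$.

By continuity it now suffices to assume \eqref{boot} at all $\sigma\ge s$, for some $s\ge s_*$, and to prove $\mathsf K(s)\le1/(2\beta_0)$. The assumption implies $r_\sigma\les\beta_\sigma^2/\beta_0^2$ and $n_{\sigma,y}(D_\sigma)\les\beta_\sigma(y)/\beta_0$ in every field. Fix $x$ and $h$ with $\beta:=\beta_s(x)\le\beta_0$, and put $\mathsf b=|\varrho_xa_s|_q+s^{1/4}$. Implicit constants below do not depend on $\beta_0$.

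\emph{Step 2: an identity.} The gradient of the potential of $\mu_{s,h}$ has covariance $C_s^{-1}+\E_sW'$. Expanding this relation and using \eqref{mart}, we get
\begin{equation}\label{ident}
\begin{aligned}
D_s&=-C_s(\E_sW')C_s+C_s\Cov_s(W)C_s,\\
R_s&=-C_s\Bigl(3\lambda D_s(y,y)+m+6\lambda^2\int C_1^3\Bigr)C_s+\int_s^\infty J_\sigma\,\E_s[D_\sigma^2]\,J_\sigma\dd\sigma .
\end{aligned}
\end{equation}
Here $J_\sigma=C_sC_\sigma^{-1}=1+(\sigma-s)C_s$, and the bracket acts by multiplication in $y$. Let $\eta\ge\eps_0$ be a small dyadic number depending on $\beta_0$. By locality, up to an error $O(s^{-2})$ it suffices to bound $s|(\psi',R_s\psi)|$ for $\psi,\psi'$ supported in $\Lambda(x,1+\eta)$ with $|\psi|_{(s)},|\psi'|_{(s)}\le1$.

\emph{Step 3: the term $A_\sigma^2$.} The operator $J_\sigma A_\sigma^2J_\sigma$ equals $9\lambda^2C_sMC_s$, where $M$ has kernel $\wick{a_\sigma^2}(y)k_\sigma(y-y')\wick{a_\sigma^2}(y')$. The field $X=\int_s^\sigma C_\tau\dd B_\tau$ is Gaussian with covariance $C_s-C_\sigma$, and $a_\sigma-X=a_s+\int_s^\sigma D_\tau\dd B_\tau$. By Lemma~\ref{loc}(c),
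\[
\|(a_\sigma-X)(y)\|_{4|s}\les b(y):=|a_s(y)|+s^{1/4}\varrho_x(y)^{-2}.
\]
Therefore, with $\wick{X^2}=X^2-\E X^2$,
\begin{equation}\label{sq}
\|\wick{a_\sigma^2}(y)-\wick{X^2}(y)\|_{2|s}\les\sigma^{1/4}b(y)+b(y)^2,\qquad \|\wick{X^2}(y)\|\les\sigma^{1/2}.
\end{equation}
By \eqref{young} and $\int k_\sigma=\sigma^{-2}$, replacing $\wick{a_\sigma^2}$ by $\wick{X^2}$ costs at most
\[
Cs^{-1+2\kappa}\int_s^\infty\sigma^{-2}(\sigma^{3/4}\mathsf b+\mathsf b^4)\dd\sigma\les\beta^2 .
\]
After the replacement, the integrated kernel is $18\lambda^2\int_s^\infty(C_s-C_\sigma)^2k_\sigma\dd\sigma=6\lambda^2C_s(y-y')^3$, with pointwise powers. It cancels the divergent constant in \eqref{ident}, because the symbol $\int(C_1(y)^3-C_s(y)^3\cos(k\cdot y))\dd y$ is $O(\log(2s+|k|^2))$. This symbol and $m$ contribute $O(s^{-1}\log s)\les\beta^2$.

\emph{Step 4: the diagonal.} We have $D_s=\E_s\int_s^\infty(\Sigma_\sigma^2-C_\sigma^2)\dd\sigma$, with operator squares, and
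\begin{equation}\label{diag}
(\Sigma_\sigma^2-C_\sigma^2)(y,y)=-6\lambda\int(k_\sigma C_\sigma)(y-z)\wick{a_\sigma^2}(z)\dd z+2(C_\sigma\delta_y,R_\sigma\delta_y)+|D_\sigma\delta_y|^2 .
\end{equation}
By \eqref{sq} and $k_\sigma\les\sigma^{-1/2}$, the conditional mean of the first term is $\les\varrho_x(y)^{-6}\sigma^{-3/2+\kappa}(\sigma^{1/4}\mathsf b+\mathsf b^2)$. The other two terms are $\les\sigma^{-1/2}\beta_\sigma(y)^2/\beta_0^2$. So $|D_s(y,y)|\les\varrho_x(y)^{-6}s^{1/2}\beta/\beta_0$. The diagonal thus contributes $\les s^{-1/2}\beta/\beta_0\le s^{-\kappa}\beta^2/\beta_0\le\beta^2$ for $s\ge s_*$.

\emph{Step 5: the term $D_\sigma^2-A_\sigma^2=R_\sigma D_\sigma+A_\sigma R_\sigma$.} We have $|J_\sigma\psi|_{(\sigma)}\les\sigma/s$. By locality, the parts of $J_\sigma\psi$ and $J_\sigma\psi'$ outside $\Lambda(x,1+2\eta)$ contribute at most $C(\beta_0)s^{-2}$. That ball is covered by eight balls $\Lambda(y,1)$ with $|y-x|\le2\eta$. For such $y$, writing $\beta_\sigma=\beta_\sigma(x)$,
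\[
r_\sigma(y)\les\beta_\sigma^2/\beta_0+(1+\beta_\sigma)1_{\Omega_\sigma},\qquad \Omega_\sigma=\{\beta_\sigma>(1+2\eta)^{-2}\beta_0\}.
\]
By Lemma~\ref{loc}(c), the contribution is $\les\beta^3/\beta_0+\beta^4/\beta_0^2+I$, where $I=s^{-1}\int_s^\infty\E_s[(1+\beta_\sigma)^21_{\Omega_\sigma}]\dd\sigma$. Altogether $r_s(x)\le C_*(\beta^2+I)$, with $C_*\ge1$ independent of $\beta_0$. Set $\beta_0=1/(4C_*)$.

It remains to show $I\le\beta^2$. We have $\sqrt{\beta_\sigma}\le(s/\sigma)^{1/3}\sqrt\beta+Y_\sigma$, with $\|Y_\sigma\|_{p|s}\les_p\sigma^{-1/5}$. If $\beta\le\beta_0/4$ or $\sigma\ge(1+16\eta)s$, then $\Omega_\sigma$ forces $Y_\sigma\ge c(\beta_0,\eta)>0$. By Markov's inequality these cases contribute at most $s^{-2}\le\beta^2/2$ for $s\ge s_*$. The remaining case contributes $O(\eta)$, which is at most $\beta_0^2/32\le\beta^2/2$ for small $\eta$.
\end{proof}

To control large fields we need tails that are better than Gaussian.

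\begin{lemma}\label{tail}
For $s\ge1$ and $p\ge2$, $\|a_s(x)\|_p\les s^{3/4}p^{3/8}$.
\end{lemma}
\begin{proof}
First start \eqref{mart} from a constant field $h_1=\mathsf h>0$, so that $a_1$ is a constant $M\ge0$. We claim that $M\les1+\mathsf h^{1/3}$, and may assume that $M$ is large. Fixed moments of $a_\sigma(y)$ are $\les M+\sigma^{1/4}$. It\^o's formula for $a_\sigma^3-3c_\sigma a_\sigma$ gives
\[
\mathsf h-M=\E W(\phi)(0)=\lambda M^3+\Bigl(m+6\lambda^2\int C_1^3\Bigr)M+3\lambda\int_1^\infty\E\bigl[a_\sigma(0)(\Sigma_\sigma^2-C_\sigma^2)(0,0)\bigr]\dd\sigma .
\]
The range $\sigma\le M^3$ contributes $O(M^{5/2})$ by Lemma~\ref{decay}. For $\sigma\ge M^3$ use \eqref{diag}. Its last two terms contribute $\les\int_{M^3}^\infty\sigma^{-5/2+2\kappa}(M+\sigma^{1/4})^5\dd\sigma\les M$. For its first term, It\^o's formula and Lemma~\ref{exp} give
\[
\E[a_\sigma(0)\wick{a_\sigma^2}(z)]=2M(C_1-C_\sigma)(z)+O(M^3+\sigma^{1/4+\kappa}).
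\]
Since $\int k_\sigma C_\sigma\les\sigma^{-3/2}$, the error here contributes $O(M^{3/2})$. The main part contributes
\[
-36\lambda^2M\int_{M^3}^\infty\!\int k_\sigma C_\sigma(C_1-C_\sigma)\dd z\dd\sigma=-6\lambda^2M\int C_1^3+O(M\log M).
\]
So $\mathsf h=\lambda M^3+O(M^{5/2})$, which proves the claim.

Now drive the processes started from $\mathsf h$ and from $0$ by the same $B$. Since $\Sigma$ has nonnegative entries, their difference stays pointwise at least $\mathsf h$, and $a_s$ is increasing in the field. Hence, for the process started from $0$, with probability at least $1/2$ the field $h_s$ lies in
\[
\mathcal A=\{h:a_s(h+\mathsf h)(x)\le M+Cs^{1/4}\}.
\]
By \eqref{lip} and Gaussian concentration, with probability at least $1-e^{-p}$ we have $h_s=h+h'$ with $h\in\mathcal A$ and $|h'|\le b:=Cs\sqrt p$. On this event (F1) gives
\[
a_s(x)\le M+Cs^{1/4}+|S_s|_{5/2}\,|(h'-\mathsf h)_+|_{5/3}\les s^{1/4}+\mathsf h^{1/3}+b^{6/5}\mathsf h^{-1/5}.
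\]
Take $\mathsf h=b^{9/4}$, and use the symmetry $\phi\to-\phi$ for the lower tail.
\end{proof}

\begin{lemma}\label{weight}
Let $\delta=1/20$, and let $u$ and $Y$ be functions of $h_s$.
\begin{itemize}
\item[(a)] $\E[\beta_s(x)|u|^2]\les s^{-\delta}\mathcal N$, where $\mathcal N=\|u\|^2+s\|\nabla u\|^2$.
\item[(b)] If $k\in\mathbb N$ and $\|Y\|_p\le p^k$ for all $p\ge2$, then $\|Yu\|\les_k\sum_{j=0}^{2k+1}s^j\|\nabla^ju\|$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) We combine Lemma~\ref{loc}(a) with the inequality $\E[G|u|^2]\le\Ent(|u|^2)+\|u\|^2\log\E e^G$. Let $s'=s^{1/8}$. Lemma~\ref{tail} gives $\E[|\varrho_xa_{s'}|_q^{8/3}|u|^2]\les s'^2s\mathcal N$. By H\"older, $\E[|\varrho_xa_{s'}|_q^2|u|^2]\les s^{15/16}\mathcal N$. For $s'\le\sigma\le\sigma'\le\min(2\sigma,s)$, the same argument under $\E_\sigma$, with Lemma~\ref{loc}(c), gives
\[
\E[|\varrho_x(a_{\sigma'}-a_\sigma)|_q^2|u|^2]\les s\sigma^{-1/2}\mathcal N .
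\]
Summing the square roots over dyadic $\sigma$ gives $\E[|\varrho_xa_s|_q^2|u|^2]\les s^{15/16}\mathcal N$.

(b) Let $\Phi_u(b)$ be the supremum of $\E[1_\Omega|u|^2]$ over events of probability at most $e^{-b}$. The function $u'=(|u|-e^{b/4}\|u\|)_+$ is supported on a set of probability at most $e^{-b/2}$. Hence $\frac b2\|u'\|^2\le\Ent(u'^2)\les s^2\Phi_{\nabla u}(b/2)$, and
\[
\Phi_u(b)\les e^{-b/2}\|u\|^2+s^2b^{-1}\Phi_{\nabla u}(b/2).
\]
Iterate $2k+1$ times. Then sum over the events $\{|Y|>eb^k\}$ with $b$ dyadic, which have probability at most $e^{-b}$.
\end{proof}

We now bring in the dynamics. Fix smooth functions $\zeta_y$, $y\in\mathbb Z^3/L\mathbb Z^3$, which are translates of one another, are supported in $\Lambda(y,1)$, and satisfy $\sum\zeta_y^2=1$. Then
\begin{equation}\label{part}
(u,u')=\sum_y(C_1\zeta_yu,\ \omega^2\zeta_yu').
\end{equation}
Define the truncated force $W^T(\phi)=\E[w_T\mid\phi]$. Along the stationary solution of \eqref{sde}, put
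\[
[G]_p=\sup_{0\le t\le1}\Bigl\|\int_0^tG(\phi_{t'},v_{t'})\dd t'\Bigr\|_p .
\]

\begin{lemma}\label{osc}
There is an absolute constant $\alpha>0$ such that, for $\gamma\ge0$ in a bounded set, $T\ge1$, $p\ge2$ and $t\le1$,
\[
[C_1\zeta_y(W-W^T)]_p\les p^4T^{-\alpha},\qquad \Bigl\|C_1\zeta_y\int_0^tW(\phi_{t'})\dd t'\Bigr\|_p\les p^4t^{1/2}.
\]
\end{lemma}
\begin{proof}
By translation invariance take $y=0$. Write $\zeta=\zeta_0$, $\beta_\sigma=\beta_\sigma(0)$ and $V_T=W^{2T}-W^T$. The operator $C_1\zeta\omega^2$ is bounded and $C_1\zeta$ is Hilbert--Schmidt. Since $C_\sigma^{-1}=\omega^2+\sigma-1$, Lemma~\ref{exp} gives
\begin{equation}\label{hs}
\|C_1\zeta C_\sigma^{-1}D_\sigma\|_{HS}\les\beta_\sigma,\qquad \|1_{\{\omega^2>\sigma/2\}}C_1\zeta C_\sigma^{-1}D_\sigma\|_{HS}\les\sigma^{-1/4}\beta_\sigma .
\end{equation}
We have $\|\beta_\sigma\|_p\les p\sigma^{-1/2+\kappa}$ and $w_1=0$. So the Burkholder--Davis--Gundy inequality gives
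\begin{equation}\label{triv}
\|C_1\zeta V_T\|_p+\|C_1\zeta W^T\|_p\les p^{3/2}T^\kappa .
\end{equation}
Let $\vartheta$ be a small absolute constant and $\alpha=\vartheta/200$. We will prove that, for $T\ge T_*$,
\begin{equation}\label{claim}
[C_1\zeta V_T]_p\le T^{-\alpha}\quad\text{for }p=T^\alpha .
\end{equation}
Together with \eqref{triv}, this bounds $\|C_1\zeta\int_0^tV_T\|_p$ by $Cp^4\min(T^{-\alpha},tT^\kappa)$ for all $p$ and $T$. Dyadic summation then proves the lemma.

For fixed $\eps$ and $L$, Lemma~\ref{loc}(a) gives $\|V_T\|_p\le C(\eps,L)p^{3/2}T^{-1/2}$, so \eqref{claim} holds for large $T$. It therefore suffices to prove \eqref{claim} at $T\ge T_*$, assuming it at all scales above $T_2=T^{64/\alpha}$. Take $\kappa\le\alpha\vartheta/64$. We write $G\preceq T^a$ if $\|G\|_p\les T^{a+C\vartheta}$ for $p\les T^\alpha$, with $C$ absolute.

By \eqref{hs}, the modes of $C_1\zeta V_T$ with $\omega^2>T$ are $\preceq T^{-1/4}$. By Plancherel and $L^{-3}\sum_k\omega_k^{-4}\les1$, it is enough to show that
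\begin{equation}\label{mode}
[(e,V_T)]_{T^\alpha}\les T^{-2\alpha}\quad\text{for }e=\zeta\cos(k\cdot x)\text{ or }\zeta\sin(k\cdot x),\ \ \omega_k^2\le T .
\end{equation}

\emph{Step 1: comparison with a cubic polynomial.} The field $X=\int_1^\infty C_\sigma\dd B_\sigma$ is Gaussian with covariance $C_1$, and $\phi-X=\int_1^\infty D_\sigma\dd B_\sigma$. Use Lemma~\ref{exp} and $C_\sigma^{-1}C_T=1+(\sigma-T)C_T$ to bound quadratic variations. For $T\le\sigma,\sigma'\le T_2$ this gives
\begin{equation}\label{pt}
(\phi-X)(x)\preceq1,\qquad C_Tw_\sigma(x)\preceq1,\qquad C_T(w_\sigma-w_{\sigma'})(x)\preceq T^{-1/4}.
\end{equation}
Let $Q^T(\phi)=\lambda(e,\wick{(K_T\phi)^3})$, Wick ordered with the variance of $K_TX$. We have
\[
\nabla(e,W^T)=\E\bigl[3\lambda K_T(e\wick{a_T^2})-(T-1)R_TC_T^{-1}e\bigm|\phi\bigr],
\]
and the second term is $\preceq1$. Also $a_T=C_Th_T-C_Tw_T$ and $\E[(C_Th_T)^2-c_T\mid\phi]=\wick{(K_T\phi)^2}$. So by \eqref{pt}, the polynomial $Q=Q^{2T}-Q^T$ satisfies
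\begin{equation}\label{cubic}
\nabla\bigl((e,V_T)-Q\bigr)\preceq T^{1/4}.
\end{equation}

\emph{Step 2: a normal form.} Let $\eta=T^{-1/2+\vartheta}$ and $\phi^r=\cos(r\omega)\phi+\omega^{-1}\sin(r\omega)v$. Define
\[
\Psi=\int_0^\eta\Bigl(1-\frac r\eta\Bigr)Q(\phi^r)\dd r,\qquad \bar Q=\frac1\eta\int_0^\eta Q(\phi^r)\dd r,\qquad G=\nabla_v\Psi,\qquad G_0=\Pi G .
\]
Then $\Lh\Psi=\bar Q-Q-(W,G)$, that is,
\begin{equation}\label{nf}
(e,V_T)+\Lh\Psi+(W-W^{T_2},G)=\Theta:=(e,V_T)-Q+\bar Q-(W^{T_2},G).
\end{equation}
Let $K$ stand for $K_T$ or $K_{2T}$, let $r\le\eta$, and put $|u|_\pm=|\varrho_0^{\mp4}u|$. Each derivative of the symbols of $\cos(r\omega)$, $\sin(r\omega)/(r\omega)$ and $K$ gains a factor $\eta+\eps$ over the respective bounds $1$, $1$ and $\hat K$. So these operators are bounded on polynomially weighted $L^2$. For the same reason, the kernel of $\mathcal K=K\cos(r\omega)$ has weighted $L^2$ norm $\les T^{3/4}$ and weighted $L^1$ norm $\les T^{3\vartheta/2}$.

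By Lemma~\ref{decay}, $K\phi^r(x)\preceq T^{1/4}$. The field $G$ is a difference of two terms of the form
\[
3\lambda\int_0^\eta(1-r/\eta)\,\omega^{-1}\sin(r\omega)K\bigl(e\wick{(K\phi^r)^2}\bigr)\dd r .
\]
Therefore
\begin{equation}\label{G}
|G|_+\preceq T^{-1/2},\qquad |C_T^{-1}G|_+\preceq T^{1/2},\qquad \sigma^{1/2}|C_T^{-1}(G_0-\E_\sigma G_0)|_+\preceq T,
\end{equation}
the last by Lemma~\ref{loc}(a). Young's inequality gives $|K(euu')|\les T^\kappa|eu|_q|u'|_-$. Hence, for $w=W^\sigma$ with $T\le\sigma\le T_2$, held fixed in the differentiation,
\begin{equation}\label{dG}
\nabla_\phi(w,G)\preceq T^{1/4},\qquad \nabla_v(w,G)\preceq T^{-1/4}.
\end{equation}
Let $\bar Q_X=\bar Q(X,v)$. Appendix~\ref{app} and Gaussian hypercontractivity give
\begin{equation}\label{gauss}
\|\bar Q_X\|_p\les p^{3/2}T^{-\vartheta/42}\log T\les T^{-2\alpha}\qquad(p=T^\alpha).
\end{equation}

\emph{Step 3: $[\Lh\Psi]_p\les T^{-1/5}$.} By \eqref{G} and the Gaussian Poincar\'e inequality, $(1-\Pi)\Psi\preceq T^{-1/2}$. Since $\Psi$ is cubic in $v$, also $\Lf\Psi\preceq T^{-1/2}$.

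Next, $\Pi Q^T(\phi^r)=\lambda(e,\wick{(\mathcal K\phi)^3})$. Let $u_\sigma=\mathcal Ka_\sigma$, and apply It\^o's formula to $(e,\wick{u_\sigma^3})$, Wick ordered with the covariance $\mathcal K^2(C_1-C_\sigma)$. Up to factors $T^{C\vartheta}$, the moments of $u_\sigma(x)$ are at most $\min(\sigma,T)^{1/4}$, and those of the martingale integrand are at most $\sigma^{-1}\min(\sigma,T)^{1/2}$. The drift is
\[
3\int e(x)u_\sigma(x)\bigl(D_\sigma\mathcal K\delta_x,(\Sigma_\sigma+C_\sigma)\mathcal K\delta_x\bigr)\dd x,
\]
with moments at most $T^{1/4+C\vartheta}\sigma^{-1/2+\kappa}\min(\sigma^{-1/2},T^{3/2}\sigma^{-2})$. Integrating in $\sigma$ gives $\Pi Q(\phi^r)\preceq T^{1/4}$, so $\Psi\preceq T^{-1/4}$. It\^o's formula for $\Psi$ along \eqref{sde} finishes the step.

\emph{Step 4: $\|\Theta\|_p\les T^{-2\alpha}$.} Let $\tau=T^{5/6}$. We split $\Theta$ into $(1-\Pi)\Theta$, $\E_\tau\Theta$ and $(1-\E_\tau)\Pi\Theta$.

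For the first part, \eqref{pt} gives $\nabla_v(\bar Q-\bar Q_X)\preceq T^{-1/4}$. With \eqref{dG}, this yields $(1-\Pi)(\Theta-\bar Q_X)\preceq T^{-1/4}$.

For the second part use the left side of \eqref{nf}. Integration by parts under $\mu_{\tau,h}$ shows that, for any vector field $F(\phi)$,
\begin{equation}\label{ibp}
\E_\tau\nabla^*F=\E_\tau(Z_\tau,F),\qquad\text{where }\nabla^*F=(\nabla U,F)-\operatorname{tr}\nabla F .
\end{equation}
Since $\Pi\Lh\Psi=-\nabla^*G_0$, we get $\E_\tau\Lh\Psi\preceq(\tau/T)^{1/2}=T^{-1/12}$. Put $\tilde V_\sigma=\E[w_{2\sigma}-w_\sigma\mid\phi,Z_\tau]$. Then $\E_\tau\tilde V_T=0$, and the Poincar\'e inequality in $Z_\tau$ with Lemma~\ref{exp} gives $(e,V_T-\tilde V_T)\preceq T^{-1/12}$. For $\sigma\ge T_2$ the same inequality bounds $(V_\sigma-\tilde V_\sigma,G_0)$, and
\[
\E_\tau(\tilde V_\sigma,G_0)=\E_\tau(w_{2\sigma}-w_\sigma,\ G_0-\E_\sigma G_0).
\]
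By \eqref{G}, both quantities have $L^p$ norm $\les T^2\sigma^{-1/3}$. Summing over $\sigma=2^jT_2$ gives $\E_\tau\Theta\preceq T^{-1/12}$.

For the third part use the right side of \eqref{nf} and Lemma~\ref{loc}(a). By \eqref{cubic}, $(e,V_T)-Q$ contributes $\preceq T^{-1/6}$. Let $T_1=T^{5/3}$. Lemma~\ref{exp}, \eqref{G} and \eqref{dG} give $\nabla(W^{T_1},G_0)\preceq(T_1/T)^{1/2}=T^{1/3}$, so $(W^{T_1},G_0)$ contributes $\preceq T^{-1/12}$. The term $(W^{T_2}-W^{T_1},G_0)$ is the conditional mean, given $\phi$, of
\[
(w_{T_2}-w_{T_1},\ \E_{T_1}G_0)+(w_{T_2}-w_{T_1},\ G_0-\E_{T_1}G_0).
\]
The first summand is a martingale increment and is $\preceq T^{-1/2}$. The second is $\preceq T^{-1/4}T_1^{-1/2}T=T^{-1/12}$, by \eqref{pt} and \eqref{G}.

It remains to treat $P=\Pi\bar Q$. Perturb $B$ on $[\tau,\infty)$ as in \eqref{lip}. Differentiating $C_\sigma\delta h_\sigma$ in $\sigma$ shows that $\delta\phi-\delta X=\int_\tau^\infty C_\sigma D_\sigma\delta h_\sigma\dd\sigma$. So the Cameron--Martin gradient of $P(\phi)-P(X)$ on $[\tau,\infty)$ is at most
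\[
C\tau^{-1/2}\Bigl(|\nabla P(\phi)-\nabla P(X)|+|\nabla P(\phi)|_+\int_\tau^\infty\beta_\sigma\frac{\mathrm d\sigma}\sigma\Bigr)\preceq\tau^{-1/2}\bigl(T^{1/4}+T^{1/2}\tau^{-1/2}\bigr).
\]
Thus $(1-\E_\tau)(P(\phi)-P(X))\preceq T^{-1/6}$. For small $\vartheta$, \eqref{gauss} finishes the step.

\emph{Step 5: $[(W-W^{T_2},G)]_p\les T^{-1}$.} The induction hypothesis and \eqref{triv} give $t^{-1/2}|C_1\int_0^tW|_-\preceq1$. Insert this in \eqref{sde}, and bound the linear terms by Lemma~\ref{decay} and Gaussian moments. We get $t^{-1/2}|K\phi_t^r-K\phi_0^r|_-\preceq T$. Interpolating between $L^2$ and $L^6$ on the support of $e$ yields
\[
t^{-1/4}\,\bigl|\omega^2\bigl(G(\phi_t,v_t)-G(\phi_0,v_0)\bigr)\bigr|_+\preceq T .
\]
For $\sigma=2^jT_2$, cut $[0,t]$ into $\lceil\sigma^{\alpha/2}\rceil$ equal intervals and freeze $G$ on each. Apply \eqref{part}, using the induction hypothesis for the frozen terms and \eqref{triv} for the errors. This gives
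\[
[(V_\sigma,G)]_p\les T^3(\sigma^{-\alpha/2}+\sigma^{\kappa-\alpha/8})\les T^3\sigma^{-\alpha/16},
\]
which sums to $O(T^{-1})$. Steps 3--5 and \eqref{nf} prove \eqref{mode}.
\end{proof}

Time averages have no useful smoothness in the initial data. To sum them over the torus we need a mixing estimate for merely square-integrable functions.

\begin{lemma}\label{mix}
Let $s\ge s_*$ and $n\ge1$. For $y\in\mathbb Z^3/L\mathbb Z^3$, let $G_y$ be a real function of $(\phi,v)|_{\Lambda(y,n)}$. Then, in every external field,
\[
\Var_s\sum_yG_y\les n^3\sum_y\E_sG_y^2 .
\]
\end{lemma}
\begin{proof}
Given $\phi$, distant $G_y$ are independent. So we may assume that $G_y$ depends only on $\phi$. Fix one such $G$ with $\E_sG^2=1$. Let $\mathsf d$ be the distance to $\Lambda(y,n)$, and put
\[
H_\sigma=\Cov_\sigma(G,\phi),\qquad b(\sigma,r)=\|e^{\mathsf d}1_{\mathsf d\ge r}H_\sigma\|_{2|s}.
\]
We claim that $b(\sigma,2)\les1/\sigma$. By \eqref{mart}, this gives $\int_s^\infty\E_s|e^{\mathsf d}H_\sigma|^2\dd\sigma\les1$. The weights $e^{-2\mathsf d}$ sum over $y$ to $O(n^3)$, so \eqref{mart} and Cauchy--Schwarz then prove the lemma.

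First let $\sigma\ge\eps^{-2}$, and let $\psi$ be supported in $\{\mathsf d\ge1\}$. By (F1), the conditional mean of $(e^{\mathsf d}\psi,\phi)$ under $\mu_{\sigma,h}$, given $\phi|_{\Lambda(y,n)}$, has gradient at most
\[
C\eps^{-2}\bigl|1_{\mathsf d\le\eps}\,S_\sigma(e^{\mathsf d}|\psi|)\bigr|\les\eps^{-2}e^{-\theta/2}|\psi|,\qquad\theta=\max(c/\eps,\,4\log\sigma).
\]
Lemma~\ref{loc}(a) gives $b(\sigma,1)\les e^{-c'/\eps}/\sigma$.

Now let $\sigma\le\eps^{-2}$. Differentiating $\E_\sigma G=\E_\sigma\E_{2\sigma}G$ gives $H_\sigma=\E_\sigma[J^\top H_{2\sigma}]$, where $J=\partial h_{2\sigma}/\partial h_\sigma$. Entrywise, $0\le J\le\exp\int_\sigma^{2\sigma}S_\tau\dd\tau$. By Lemma~\ref{decay}, for $1+\sigma^{-1/4}\le r\le2$,
\[
b(\sigma,r)\le C\,b(2\sigma,r-\sigma^{-1/4})+Ce^{-c\sigma^{1/4}} .
\]
Iterate until the scale exceeds $\eps^{-2}$. The total loss in $r$ is less than $1$, and the accumulated constant is polynomial in the scale. The claim follows.
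\end{proof}

In the next two lemmas $\gamma\in\{0,1\}$, and $f$ is a real function in $\mathcal C=C_c^\infty(\cH^2)+\{\text{constants}\}$ with $\rho(f)=0$. Put
\[
g=\Pi f,\qquad g_s=\E_sg,\qquad H_s=\nabla_hg_s=\Cov_s(g,\phi),\qquad N_s=\nabla_h^2g_s .
\]

\begin{lemma}\label{far}
There is an absolute constant $\varpi\ge2$ such that, for $s\ge s_*$ and $T=s^\varpi$,
\[
\bigl|\E[g\,(W-w_T,C_sH_s)]\bigr|\les s^{-5}\|f\|(\|f\|+\|\cL f\|).
\]
\end{lemma}
\begin{proof}
All exponents $C$ in this proof are absolute. Define
\begin{gather*}
\Theta_y=C_1\zeta_y(W-W^T),\qquad \Theta_y'=C_1\zeta_y\bigl(W^T-\E[w_T\mid\phi,Z_s]\bigr),\\
\Psi_y=\int_0^1(1-t)e^{t\cL^*}\Theta_y\dd t,\qquad \bar\Theta_y=\int_0^1e^{t\cL^*}\Theta_y\dd t .
\end{gather*}
Then $\Theta_y=\bar\Theta_y-\cL^*\Psi_y$. The adjoint $\cL^*$ is $\cL$ conjugated by $v\to-v$.

\emph{Step 1: approximation by local functions.} Let $G_y$ be $\Theta'_y$, $\Psi_y$ or $\bar\Theta_y$. Let $G_y^n$ be its conditional mean given $(\phi,v,Z_s)|_{\Lambda(y,n)}$. We claim that
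\begin{equation}\label{ql}
\|G_y\|_p\les p^4T^{-\alpha},\qquad \|G_y-G_y^n\|_p\les(pT)^Ce^{-c\sqrt n/p}.
\end{equation}
The first bound follows from Lemma~\ref{osc} for $\Psi_y$ and $\bar\Theta_y$. For $\Theta'_y$ it follows from \eqref{hs} and the Poincar\'e inequality in $Z_s$. By locality, the derivative of $C_1\zeta_yw_T$ in the variables $(\phi,Z_s)$ outside $\Lambda(y,n)$ has Hilbert--Schmidt norm $\les T^2e^{-n}$. So the conditional form of Lemma~\ref{loc}(a) gives the second bound for $\Theta_y'$, and also for $C_1\zeta_yW^T$. The conditional mean of $C_1\zeta_yW^T$ is moreover $CT\eps^{-2}$-Lipschitz, by the same lemma.

For $\Psi_y$ and $\bar\Theta_y$ we may assume that $n$ is large. Run two stationary solutions $\phi,\phi'$ with the same noise, from data that agree on $\Lambda(y,n)$ and are conditionally independent outside it. On a time interval of length $\eps$ we have $\sup_t|\phi_t(x)|\le\eps^{-1}\int|\phi_t(x)|\dd t+\int|v_t(x)|\dd t$, which is sub-Gaussian of size $\eps^{-1/2}$. So, outside an event of probability $\les e^{-c\sqrt n}$,
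\[
\phi^2,\ \phi'^2\le\sqrt n\,\eps^{-2}\quad\text{on }[0,1]\times\Lambda(y,n).
\]
On this set, $u=\phi-\phi'$ satisfies
\[
|u_t(x)|\le C\sqrt n\,\eps^{-2}\int_0^t(t-t')\max_{|x'-x|\le\eps}|u_{t'}(x')|\dd t' .
\]
After $n/(2\eps)$ iterations we get $|u|\les e^{-n/\eps}$ on $[0,1]\times\Lambda(y,n/2)$. On the good event, replace $W^T$ by its conditional mean given $\phi|_{\Lambda(y,n/2)}$ and use this bound. On the bad event use Lemma~\ref{osc} and H\"older. This proves \eqref{ql}.

By telescoping, $G_y=\sum_nG_{y,n}$, where $G_{y,n}$ depends only on $\Lambda(y,n)$. By \eqref{ql}, the function $Y_y(h_s)=\sum_nn^{10}\|G_{y,n}\|_{4|s}$ satisfies $\|Y_y\|_p\les p^CT^{-\alpha/2}$.

\emph{Step 2: summation.} Let $F_y=\omega^2\zeta_yC_sH_s$, and let a tilde denote centering by $\E_s$. We claim that
\begin{equation}\label{sum}
\Bigl\|\sum_y(\tilde G_y,F_y)\Bigr\|+\Bigl\|(1-\E_s)\sum_y(\tilde G_y,\nabla_hF_y\,v)\Bigr\|\les s^CT^{-\alpha/2}\|f\| .
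\end{equation}
Condition on $h_s$ and fix $n$. Then $Z_s=h_s-(s-1)\phi$ is a local function of $\phi$, so Lemma~\ref{mix} applies to the first sum.

For the second sum, let $\mathcal U_y$ be the union of the $M\les n^3$ unit cubes that meet $\Lambda(y,n)$. Lemma~\ref{mix} applies to the part containing $1_{\mathcal U_y}v$. For the rest, let $\mathcal A$ contain each unit cube independently with probability $1/(2M)$. The rest is then $O(M)$ times the average over $\mathcal A$ of
\[
\sum_{y:\ \mathcal U_y\cap\mathcal A=\emptyset}(\tilde G_{y,n},\ \nabla_hF_y\,1_{\mathcal A}v).
\]
Here $1_{\mathcal A}v$ is independent of all the $G_{y,n}$ that occur. So the second moment is at most $\E_s|\sum\nabla_hF_y^\top\tilde G_{y,n}|^2$, to which Lemma~\ref{mix} applies componentwise.

Summing over $n$, the square of the left side of \eqref{sum} is $\les\sum_y(\|Y_yF_y\|^2+\|Y_y\nabla_hF_y\|^2)$. By Lemma~\ref{loc}(b), $\sum_y\|\nabla_h^jF_y\|^2\les\|\nabla_h^jH_s\|^2\les_j\|f\|^2$. Lemma~\ref{weight}(b) now gives \eqref{sum}.

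\emph{Step 3: conclusion.} Let $\tilde f=f-g_s$. Since $\E_s(W-w_T)=0$, by \eqref{part} the quantity to be bounded is
\[
\E\Bigl[\tilde f\sum_y(\Theta_y'+\bar\Theta_y-\cL^*\Psi_y,\ F_y)\Bigr].
\]
Since $\E_s\tilde f=0$, the first two terms are bounded by \eqref{sum}. For the third, let $\cL$ act with $Z$ frozen, so that $\cL u(h_s)=-\cL^*u(h_s)=(s-1)(v,\nabla u)$. Split $\Psi_y=\tilde\Psi_y+\E_s\Psi_y$. We obtain
\begin{align*}
\E\Bigl[\tilde f\sum_y(\cL^*\Psi_y,F_y)\Bigr]={}&\E\Bigl[\cL\tilde f\sum_y(\tilde\Psi_y,F_y)\Bigr]+(s-1)\E\Bigl[\tilde f\sum_y(\tilde\Psi_y,\nabla_hF_y\,v)\Bigr]\\
&-(s-1)\E\Bigl[\tilde f\,\Bigl(v,\Cov_s\Bigl(\sum_y(\Psi_y,F_y),\phi\Bigr)\Bigr)\Bigr].
\end{align*}
We have $\|\cL\tilde f\|\les\|\cL f\|+s\|f\|$. So by \eqref{sum}, every term is $\les s^CT^{-\alpha/2}\|f\|(\|f\|+\|\cL f\|)$. Take $\varpi$ large.
\end{proof}

The last lemma replaces the divergence lemma of \cite{CLW}. We now fix $\kappa$ so small that also $4\kappa\varpi\le\delta$.

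\begin{lemma}\label{test}
Let $s_0\ge s_*$, $s_j=2^js_0$ and $\mathsf V=\|g-g_{s_0}\|$. The fields $F^J(\phi)=\int_{s_0}^{s_J}\E[C_sH_s\mid\phi]\dd s$ satisfy, uniformly in $J$ and $s_0$,
\begin{gather}
s_0^{1/2}\|F^J\|+\|\nabla F^J\|\les\mathsf V,\label{H1}\\
\limsup_{J\to\infty}\bigl|\mathsf V^2-\E[g\,\nabla^*F^J]\bigr|\les s_0^{-\delta/4}\mathsf V^2+s_0^{-4}\|f\|(\|f\|+\|\cL f\|).\label{div}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{mart}, $\mathsf V^2=\int_{s_0}^\infty\|H_s\|^2\dd s$, which gives the bound on $\|F^J\|$. The function $\beta_s(x)^{1/2}$ is $Cs^{-1/2}$-Lipschitz in $h$. Apply Lemma~\ref{weight}(a) to $H_s(x)$, $\nabla H_s(x)$ and $\beta_s(x)^{1/2}H_s(x)$, integrate in $x$, and use Lemma~\ref{loc}(b). For $s\ge s_0$ this gives
\begin{equation}\label{bH}
\|\beta_sH_s\|^2\les s^{-1-\delta}\mathsf V^2,\qquad \|N_s\beta_s^{1/2}\|^2\les s^{-2-\delta}\mathsf V^2 .
\end{equation}

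\emph{Proof of \eqref{div}.} Integration by parts gives $\E_s\nabla g=C_s^{-1}H_s+\Cov_s(g,W)$. Hence
\[
\E[g\,\nabla^*F^J]=\int_{s_0}^{s_J}\Bigl(\|H_s\|^2+\E[g\,(W-w_s,C_sH_s)]\Bigr)\dd s .
\]
With $T=s^\varpi$, Lemma~\ref{far} handles $W-w_T$. In the remaining part we may replace $g$ by $g-g_s$, whose norm is at most $\mathsf V$. Lemmas~\ref{exp} and~\ref{loc}(c), locality and \eqref{bH} give
\[
\|(w_T-w_s,C_sH_s)\|^2=\int_s^T\|D_\sigma C_\sigma^{-1}C_sH_s\|^2\dd\sigma\les\frac{\|\beta_sH_s\|^2}{s^2}\int_s^T\Bigl(\frac s\sigma\Bigr)^{1-2\kappa}\dd\sigma\les s^{-2-\delta/2}\mathsf V^2 .
\]
Integrating in $s$ proves \eqref{div}.

\emph{Proof of the gradient bound.} We have $\nabla F^J=\E[\int_{s_0}^{s_J}Y_s\dd s\mid\phi]$ with $Y_s=K_sN_s$. We show that the blocks $I_j=[s_j,s_{j+1}]$ are almost orthogonal. Put
\[
b_j=\sum_{i\ge j}2^{-(i-j)/4}\Bigl(\int_{I_i}\|H_s\|^2\dd s\Bigr)^{1/2}+s_j^{-\delta/4}\mathsf V,\qquad M_\tau=(1-\tau C_\tau)^{1/2}.
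\]
Then $\sum b_j^2\les\mathsf V^2$. Differentiating the backward equation of \eqref{mart} in $h$ gives $\mathrm dH_s=N_s\dd B_s-\Sigma_sH_s\dd s$. So $H_s=\int_s^\infty\E_s[(C_\sigma+D_\sigma)H_\sigma]\dd\sigma$. The operator norm of $M_\tau C_\sigma$ is at most $\sigma^{-1}(\sigma/\tau)^{1/4}$. With Lemma~\ref{exp} and \eqref{bH}, we get for $s\in I_j$
\[
\|H_s\|\les s_j^{-1/2}b_j,\qquad \|M_\tau H_s\|\les s_j^{-1/2}b_j\bigl((s_j/\tau)^{1/4}+s_j^{-\delta/4}\bigr).
\]
Apply It\^o's formula to $|H_s|^2$ and $|M_\tau H_s|^2$, and use the symmetry of $N_s$. Together with \eqref{bH}, this yields
\begin{equation}\label{blocks}
\int_{I_j}\bigl(\|Y_s\|+\|Y_s\beta_s^{1/2}\|\bigr)\dd s\les b_j,\qquad \int_{I_j}\|Y_sM_\tau\|\dd s\les b_j\bigl((s_j/\tau)^{1/8}+s_j^{-\delta/8}\bigr).
\end{equation}
Let $P_j=s_j^2C_{s_j^2}$. By \eqref{blocks}, $\sum_j\int_{I_j}\|Y_s(1-P_j)\|\dd s\les\mathsf V$. It remains to sum the terms $Y^j=\int_{I_j}Y_sP_j\dd s$, for which $\|Y^j\|\les b_j$. For $\sigma\ge s_j$ we have
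\begin{equation}\label{reg}
\int_{I_j}\|Y_sP_jM_\sigma\|\dd s\les b_j(s_j/\sigma)^{\delta/16}.
\end{equation}
For $\sigma\le s_j^3$ this is \eqref{blocks}. For larger $\sigma$ it follows from $P_jM_\sigma\le s_j\sigma^{-1/2}$.

Let $s\in I_j$ and $\sigma\in I_i$ with $i\ge j+2$. Given $h_s$, the law of $h_\sigma$ is a Gaussian convolution. Its Fisher information matrix is
\[
\mathcal I=\frac1{\sigma-s}-\E_s\Sigma_\sigma\ \les\ \frac1\sigma\Bigl(\frac s\sigma+M_\sigma^2+\Bigl(\frac s\sigma\Bigr)^{1/3}\beta_s\Bigr),
\]
where the inequality holds for quadratic forms, by Lemmas~\ref{exp} and~\ref{loc}(c). Put $\Xi=Y_sP_jP_i$. Since $Y_\sigma=\nabla_h(K_\sigma H_\sigma)$, integration by parts in $h_\sigma$ gives
\[
|\E\langle Y_sP_j,Y_\sigma P_i\rangle_{HS}|\le\|H_\sigma\|\,\bigl(\E\operatorname{tr}\Xi\,\mathcal I\,\Xi^\top\bigr)^{1/2}.
\]
By locality, $\|\Xi\beta_s^{1/2}\|\les\|Y_s\beta_s^{1/2}\|$. So \eqref{blocks} and \eqref{reg} give $|\E\langle Y^j,Y^i\rangle_{HS}|\les2^{-(i-j)\delta/16}b_ib_j$. Summing over $i$ and $j$ proves \eqref{H1}.
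\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Plancherel in time, it suffices to prove, for $\xi\in\mathbb R$ and complex $f\in\mathcal C$ with $\rho(f)=0$,
\begin{equation}\label{freq}
\|f\|\les\|\nabla_vf\|+\|(i\xi-\Lh)f\|_{L^2(\mu;H_v^{-1})},\qquad \|f\|\les\|(1-\Pi)f\|+\|(i\xi-\Lh)f\| .
\end{equation}
Let $\gamma\in\{0,1\}$, and first take $f$ real. As in \cite{CLW}, test against $(v,F)$, with $F=F^J$:
\[
\E[g\,\nabla^*F]=\E\bigl[f\bigl((v,\nabla F\,v)-\operatorname{tr}\nabla F\bigr)\bigr]+\E[(\cL f+\gamma f)(v,F)] .
\]
Both test functions on the right are annihilated by $\Pi$. Their norms are at most $\sqrt2\|\nabla F\|$ and $\|F\|$. So Lemma~\ref{test} gives, for all large $s_0$,
\begin{equation}\label{high}
\|g-g_{s_0}\|\les\|(1-\Pi)f\|+s_0^{-1/2}\|(1-\Pi)\cL f\|+s_0^{-2}(\|f\|+\|\cL f\|).
\end{equation}
This extends to complex $f$. Put $u=(i\xi-\cL)f$ and $\mathcal D=\|(1-\Pi)f\|+\|u\|$. Choose $s_0=\bar s+\xi^2$, with $\bar s$ large. Then \eqref{high} gives $\|g-g_{s_0}\|\les\mathcal D+s_0^{-3/2}\|f\|$.

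If $\xi^2\le\bar s$, Lemma~\ref{loc}(b) gives $\|g\|\les\bar s^{1/2}\mathcal D+\bar s^{-1}\|f\|$. If $\xi^2>\bar s$, use $i\xi g=\Pi u-\nabla^*\Pi(vf)$ and \eqref{ibp} to get
\[
\|g_{s_0}\|\le|\xi|^{-1}\bigl(\|u\|+s_0^{1/2}\|(1-\Pi)f\|\bigr)\les\mathcal D .
\]
Fixing $\bar s$ large enough, we obtain $\|f\|\les\mathcal D$ in both cases. For $\gamma=0$ this is the second inequality in \eqref{freq}.

Now let $\gamma=1$. Then $\|(1-\Pi)f\|^2\le\|\nabla_vf\|^2\le\|u\|\|f\|$, so $\|f\|\les\|(i\xi-\cL)f\|$. The space $\mathcal C$ is a core for $\cL$ \cite[Section 5.2]{HN}, and the same bound holds for $\cL^*$ by reflecting $v$. So $f'=(-i\xi-\cL^*)^{-1}f$ exists with $\rho(f')=0$. By the energy identity, $\|f'\|+\|\nabla_vf'\|\les\|f\|$. The identity $\|f\|^2=\langle(i\xi-\Lh-\Lf)f,f'\rangle$ now gives the first inequality in \eqref{freq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
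Let $\gamma>0$, let $f\in\mathcal C$ have mean zero, and put $u=(i\xi-\cL)f$. Then $\gamma\|\nabla_vf\|^2\le\|u\|\|f\|$, and \eqref{freq} gives $\|f\|\les(1+\gamma)\|\nabla_vf\|+\|u\|$. Hence $\|(i\xi-\cL)f\|\ge\nu\|f\|$ for all $\xi\in\mathbb R$. By Wei's theorem \cite{Wei}, a contraction semigroup on a Hilbert space whose generator satisfies this bound has norm at most $e^{\pi/2-\nu t}$.

For $\Lh-\gamma(1-\Pi)$, argue in the same way with the second inequality in \eqref{freq}. Here $\mathcal C$ is a core because the Hamiltonian flow preserves it.

For the converse, $f=L^{-3/2}\int\phi$ has $\|f\|^2=\chi$ and $\|\cL f\|=1$. The identity $f=-\int_0^\infty e^{t\cL}\cL f\dd t$ gives $\sqrt\chi\le M/\nu'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\psi$ be a Schwartz function. By Lemmas~\ref{decay} and~\ref{osc} and by \eqref{part}, the processes $(\psi,\phi_t)$ and $(\psi,v_t)$ have uniformly bounded moments, and their increments over a time $t\le1$ are $O(t^{1/2})$ in every $L^p$. The criteria of Kolmogorov and Mitoma give tightness. On the lattice, the covariance bound follows from the Markov property and Theorem~\ref{thm1}. It passes to the limit for bounded continuous $F$ and $G$, and extends to $L^2$ by density.
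\end{proof}

\appendix
\section{Time averages for the free field}\label{app}

We prove that $\|\bar Q_X\|\les T^{-\vartheta/42}\log T$, as used in \eqref{gauss}.

\begin{lemma}\label{disp}
For $N\ge1$, $0<|r|\le1$ and $x\in\Lambda$,
\[
\Bigl|L^{-3}\sum_{\omega_k\le N}e^{i(r\omega_k+k\cdot x)}\Bigr|\les N^3(N|r|)^{-1/7}.
\]
\end{lemma}
\begin{proof}
Assume $r>0$ and $Nr\ge1$, and put $\eta=\frac12(Nr)^{-1/7}$. Write $\omega_k^2=b^2+2\eps^{-2}z$, where $z=1-\cos\eps k_1$ and $b$ depends only on $(k_2,k_3)$. The terms with $b\le\eta N$ contribute $O(\eta^2N^3)$. For the other terms we use
\[
\omega^3\partial_{k_1}^2\omega=b^2\bigl(1-z-z^2/(\eps b)^2\bigr).
\]
The bracket is concave in $z$, equals $1$ at $z=0$, and has a root $z_0\in(0,1)$. So its modulus is at least $|1-z/z_0|$. The terms with $|1-z/z_0|\le\eta$ contribute $O(\eta N^3)$.

The remaining values of $k_1$ form at most three intervals, on which $\eta^3/N\les|\partial_{k_1}^2\omega|\les1/(\eta N)$. Van der Corput's second derivative test bounds an exponential sum of length $n$, whose phase has second derivative of modulus between $a$ and $Aa$, by $C(Ana^{1/2}+a^{-1/2})$. Here $n\les NL$, $a\sim r\eta^3/(NL^2)$ and $A\sim\eta^{-4}$. So the sum over $k_1$ is $\les LN\eta^{-5/2}(Nr)^{-1/2}\les LN\eta$.
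\end{proof}

For $i,j\in\{1,2\}$ let $g_{ij}$ be the kernel of $K_{iT}K_{jT}\omega^{-2}\cos(r\omega)$. Wick's theorem gives
\[
|\E[Q(X^{r'+r})Q(X^{r'})]|\les|g_{22}^3-2g_{12}^3+g_{11}^3|_1\les\max_{i,j}|g_{ij}|_3^2\ \max_i|g_{i2}-g_{i1}|_3 .
\]
By Hausdorff--Young, $|g_{ij}|_3\les(\log T)^{2/3}$. The difference $d=g_{i2}-g_{i1}$ has symbol $n(\omega)\cos(r\omega)$, where $n=TK_{iT}C_TC_{2T}$. So $|d|_2\les T^{-1/4}$.

Write $n(\omega)=-\int_\omega^\infty n'(N)\dd N$, and note that $|n'(N)|\les NT^2(T+N^2)^{-4}$. Lemma~\ref{disp} then gives $|d|_\infty\les T^{1/2}(\sqrt T|r|)^{-1/7}$. By interpolation, $|d|_3\les(\sqrt T|r|)^{-1/21}$. Averaging over $|r|\le T^{-1/2+\vartheta}$ yields $\|\bar Q_X\|^2\les T^{-\vartheta/21}(\log T)^{4/3}$.

\end{document}
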